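# The L¹ norm of the exponential sum over primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\int_0^1|\sum_{n\le N}\Lambda(n)e(n\alpha)|\,d\alpha\asymp\sqrt{N\log N}$, which is the order of magnitude predicted by Vaughan in 1988. The previous lower bound was $\sqrt N$. We pair the sum with a test function whose Fourier coefficients are Ramanujan sums, with moduli running a power of $N$ beyond $\sqrt N$. To control the fourth moment of this function, we prove a power-saving bound for the Gowers $U^3$ norm of the Möbius function. Both results use the recently proved zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $S(\alpha)=\sum_{n\le N}\Lambda(n)e(n\alpha)$. The best previously known bounds for the $L^1$ norm of $S$ are
$$\sqrt N\ll\int_0^1|S(\alpha)|\,d\alpha\le\Big(\frac1{\sqrt2}+o(1)\Big)\sqrt{N\log N}.$$
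The lower bound is due to Vaughan [V], and Eckels, Jin, Ledoan and Tobin [EJLT] gave another proof. The upper bound is due to Goldston [Gol].

Vaughan thought it likely that the integral is asymptotic to a constant multiple of $\sqrt{N\log N}$, "but if true this must lie very deep". Chou, Haag, Huryn and Ledoan [CHHL] call the assertion $\int|S|\gg\sqrt{N\log N}$ the *Vaughan Lower Bound Conjecture*. They deduce it from a conjectural mean-square estimate for prime pairs, which is far stronger than what is known to follow from the Generalized Riemann Hypothesis (GRH).

We prove this conjecture, and we prove it for every dense set of primes.

**Theorem 1.** *Let $N$ be large. Let $0\le b_n\le\log N$ be supported on the prime powers $n\le N$, and suppose that $\rho=N^{-1}\sum_nb_n\ge N^{-1/4}$. Then*
$$\int_0^1\Big|\sum_{n\le N}b_ne(n\alpha)\Big|\,d\alpha\gg\rho^{3/2}\sqrt{N\log N},$$
*with an absolute implied constant. In particular,*
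$$\int_0^1|S(\alpha)|\,d\alpha\asymp\sqrt{N\log N}.$$

Since $\int|S|^2\sim N\log N$, Cauchy–Schwarz shows that $|S(\alpha)|\gg\sqrt{N\log N}$ on a set of measure $\gg1$. Hence $\int|S|^p\asymp_p(N\log N)^{p/2}$ for every $0<p\le2$. We do not obtain an asymptotic formula.

The main step is of independent interest. For a positive integer $X$, put $\mu_X=\mu1_{[1,X]}$ and
$$\mathcal U(X)^8=X^{-4}\sum_{n\in\mathbb Z}\sum_{\mathbf h\in\mathbb Z^3}\prod_{\omega\in\{0,1\}^3}\mu_X(n+\omega\cdot\mathbf h).$$
Up to a bounded factor, $\mathcal U(X)$ is the Gowers norm $\|\mu\|_{U^3[X]}$.

**Theorem 2.** *There is an absolute constant $c>0$ such that $\mathcal U(X)\ll X^{-c}$.*

The work of Green and Tao [GT] gives $\mathcal U(X)=o(1)$, and Tao and Teräväinen [TT] obtained quantitative bounds. The best previous bound is Leng's [L], which gives $\exp(-(\log X)^{c})$ when there are no Siegel zeros. To our knowledge, neither of our theorems was known even under GRH.

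### Results used

Apart from textbook tools, we use two inputs.

**Input A.** *There is $c_0\in(0,1/2)$ such that*
$$\sup_\theta\Big|\sum_{n\le X}\mu(n)e(n\theta)\Big|\ll X^{1-c_0}.\tag{1}$$

Baker and Harman [BH] proved that if no Dirichlet $L$-function vanishes in $\Re s>\sigma$, where $3/5\le\sigma<1$, then the left side is $O_\varepsilon(X^{(1+\sigma)/2+\varepsilon})$. The 2026 preprint [O] proves this nonvanishing with $\sigma=7/8$, so any $c_0<1/16$ is admissible. This is our only use of [O], and any fixed zero-free half-plane would suffice.

A map $\varphi$ is a *Freiman $k$-homomorphism* if $\varphi(h_1)+\dots+\varphi(h_k)$ depends only on $h_1+\dots+h_k$. It is then also a Freiman $j$-homomorphism for every $j\le k$.

**Input B** (Gowers [Gow, Proposition 6.1 and Corollary 7.6]). *There is an absolute constant $C$ with the following property. Let $R$ be prime and $0<\delta\le1/2$. Let $f:\mathbb Z/R\to[-1,1]$ satisfy $\|f\|_{U^3(\mathbb Z/R)}\ge\delta$. Then there are a set $H\subset\mathbb Z/R$ with $|H|\ge\delta^CR$ and a Freiman $8$-homomorphism $\varphi:H\to\mathbb Z/R$ such that*
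$$\Big|\sum_nf(n)f(n+h)e(\varphi(h)n/R)\Big|\ge\delta^CR\qquad(h\in H).$$

Here $U^3(\mathbb Z/R)$ is the usual norm, defined by averages. For $R>2X$ we have
$$\|\mu_X\|_{U^3(\mathbb Z/R)}=(X/R)^{1/2}\,\mathcal U(X).\tag{2}$$

### Method

We start from the idea behind the variance lower bounds of Harper and Soundararajan [HS, Proposition 3] and Mastrostefano [M]. To bound an exponential sum from below, they pair it with an auxiliary function that has the same shape near every reduced fraction $a/q$ with a given denominator. The pairing then reduces to sums twisted by the Ramanujan sum $c_q(n)$. These can be evaluated without information on individual progressions modulo $q$. A related kernel appears in [EJLT].

Those arguments take $q\ll\sqrt N$, so the arcs essentially do not overlap. We take $\sqrt N<q\le N^{1/2+\eta}$. The arcs now overlap heavily, and we must show that their signs $\mu(q)$ give square-root cancellation in $L^4$. The denominators of four nearby fractions are four linear forms in two variables, so this follows from Theorem 2.

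For Theorem 2 we avoid the full inverse theorem for the $U^3$ norm, whose losses are too large. We show directly that the homomorphism in Input B is incompatible with bilinear structure unless it is nearly constant on a large set. This reduces $U^3$ to $U^2$ with polynomial losses, in the spirit of Peluse's degree lowering [P].

Throughout, $\mathbb T=\mathbb R/\mathbb Z$, and $\|\theta\|$ is the distance from $\theta$ to the nearest integer.

## 2. Theorem 2 implies Theorem 1

We may assume that $c\le1/2$ in Theorem 2. Put
$$\eta=c/200,\quad J=\lfloor\eta\log_2N\rfloor,\quad K=2^J,\quad Q=\lceil\sqrt N\rceil,\quad X=KQ.$$
For each reduced fraction $r=a/q\in\mathbb Q$ with $Q<q\le X$, define
$$w_r(\alpha)=\frac{N\mu(q)}q\,1_{|\alpha-r|\le1/(4N)},\qquad\text{and set}\qquad F(\alpha)=\sum_rw_r(\alpha).$$
The function $F$ is real and $1$-periodic. Write $T(\alpha)=\sum_nb_ne(n\alpha)$.

**Lemma 3.** $\int_0^1TF\,d\alpha\gg\rho N\log N$.

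*Proof.* For $1\le n\le N$,
$$\int_0^1F(\alpha)e(n\alpha)\,d\alpha=\frac{\sin(\pi n/2N)}{\pi n/N}\sum_{Q<q\le X}\frac{\mu(q)c_q(n)}q.\tag{3}$$
The first factor lies in $[1/\pi,1/2]$. If $n$ is a power of a prime $p$, then $\mu(q)c_q(n)=\mu^2(q)(1-p1_{p\mid q})$. So (3) is $O(\log N)$ for every prime power $n$. For primes $n>X$ it is at least
$$\frac1\pi\sum_{Q<q\le KQ}\frac{\mu^2(q)}q\gg\log N.$$
There are $O(X)$ other prime powers up to $N$. Their contribution is negligible, since $X\log^2N=o(\rho N)$. ∎

Put $g(q)=\mu(q)(Q/q)1_{Q<q\le X}$, so that $|g|\le1$.

**Lemma 4.** *For $i=2,3,4$, let $L_i=m_ix+n_iy$ be integer linear forms with $|m_i|\le2K^2$ and $0<|n_i|\le K^2$. For any arithmetic progressions $P,P'\subset[1,X]$,*
$$\sum_{x\in P,\ y\in P'}g(x)g(L_2)g(L_3)g(L_4)\ll K^4X^{2-c}\log^2X.$$

*Proof.* Choose a prime $R\in(8K^2X,16K^2X]$. The sum is unchanged if we regard $g,P,P'$ as living on $\mathbb Z/R$.

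By partial summation, $g=\sum_{Q\le t\le X}\gamma_t\mu_t$ with $\sum|\gamma_t|\le2$. Hence (2) and Theorem 2 give $\|g\|_{U^3(\mathbb Z/R)}\ll X^{-c}$.

The Fourier coefficients of a progression in $\mathbb Z/R$ have $\ell^1$ norm $O(\log R)$. After expanding $1_P$ and $1_{P'}$, it therefore suffices to bound the complete sum over $(\mathbb Z/R)^2$, twisted by a linear phase, by $R^2\|g\|_{U^3}$. Since $n_2$ is invertible modulo $R$, the phase can be absorbed into $g(x)$ and $g(L_2)$. This does not change the $U^3$ norm.

Now replace $(x,y)$ by $(x,y)+\sum_{i=2}^4t_i(1,-m_i/n_i)$, and average over $t_2,t_3,t_4\in\mathbb Z/R$. The form $L_i$ does not depend on $t_i$, and the first factor is evaluated at $x+t_2+t_3+t_4$. Three applications of Cauchy–Schwarz remove the last three factors and give the required bound. ∎

**Proposition 5.** $\int_0^1F^4\,d\alpha\ll(N\log N)^2$.

*Proof.* Expand $F^4=\sum w_{r_1}w_{r_2}w_{r_3}w_{r_4}$.

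*Paired tuples.* Let $Y\ge Q$. Reduced fractions with denominators in $(Y,2Y]$ are $1/(4Y^2)$-separated. An interval of length $1/(2N)$ therefore contains at most $1+2Y^2/N\le3Y^2/N$ of them. Summing over the $J$ dyadic ranges gives $\sum_rw_r(\alpha)^2\le3JN$ for every $\alpha$. So the tuples in which no fraction occurs exactly once contribute at most $3(3JN)^2$.

*The remaining tuples.* Sort these by the pattern of equalities among the $r_i$. There are boundedly many patterns. Fix one, and relabel so that $r_1$ differs from $r_2,r_3,r_4$. Write $r_i=a_i/q_i$. After unfolding the integral, this pattern contributes
$$\frac{N^3}{Q^4}\sum_{r_1\in[0,1)}\ \sum_{r_2,r_3,r_4}\Big(\frac12-N\operatorname{diam}\{r_1,\dots,r_4\}\Big)_+\prod_{i=1}^4g(q_i).\tag{4}$$
We show that (4) is $O(N^2)$.

Put $x=q_1$. There are unique integers $b,y$ with $bx-a_1y=1$ and $1\le y\le x$. The map $a_1\mapsto y$ is a bijection on the reduced residues modulo $x$. As $(a_1,x)$ and $(b,y)$ form a basis of $\mathbb Z^2$, we may write uniquely
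$$(a_i,q_i)=m_i(a_1,x)+n_i(b,y),\qquad\gcd(m_i,n_i)=1.$$
Then $(m_1,n_1)=(1,0)$, and
$$q_i=L_i(x,y):=m_ix+n_iy,\qquad r_i-r_1=\frac{n_i}{xL_i(x,y)}.$$
Conversely, any primitive vectors $(m_i,n_i)$ with $Q<L_i\le X$ give admissible fractions. The equality pattern of the $r_i$ is that of the vectors $(m_i,n_i)$, so it places no condition on $x,y$.

In a nonzero term we have $0<|n_i|\le X^2/(2N)\le K^2$ and $|m_i|\le K+|n_i|\le2K^2$ for $i\ge2$. Hence (4) is $N^3Q^{-4}$ times a sum of $O(K^{12})$ expressions
$$\Sigma=\sum_{\substack{1\le y\le x\le X\\ \gcd(x,y)=1}}W(x,y)\,g(x)g(L_2)g(L_3)g(L_4),$$
where
$$W(x,y)=\Big(\frac12-\operatorname{diam}\Big\{\frac{Nn_i}{\max(x,Q)\max(L_i,Q)}:1\le i\le4\Big\}\Big)_+.$$
The maxima change nothing on the support of the summand. They ensure that $W$ is $O(K^4/Q)$-Lipschitz everywhere. Also $0\le W\le1/2$.

Let $D=K^{14}$ and $Z=K^{33}$. Detect coprimality by $\sum_{d\mid x,\,d\mid y}\mu(d)$. The terms with $d>D$ contribute $O(X^2/D)$.

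For each $d\le D$, divide $[1,X]$ into $Z$ intervals of length $O(X/Z)$, and so divide $[1,X]^2$ into $Z^2$ boxes. The diagonal boxes contain $O(X^2/Z)$ points in total. On every other box the condition $y\le x$ is constant, and $W$ varies by $O(K^5/Z)$. Applying Lemma 4 on these boxes gives
$$\Sigma\ll X^2\Big(\frac1D+\frac{DK^5}Z+DZ^2K^4X^{-c}\log^2X\Big)\ll X^2K^{-14}=Q^2K^{-12}.$$
Here we used $K^{98}\le N^{0.49c}$ and $X^c\ge N^{c/2}$. Therefore (4) is $O(N^3Q^{-2})=O(N^2)$. ∎

*Proof of Theorem 1.* Parseval's identity gives $\int|T|^2\le\rho N\log N$. By Lemma 3, Hölder's inequality and Proposition 5,
$$\rho N\log N\ll\Big(\int|T|\Big)^{1/2}\Big(\int|T|^2\Big)^{1/4}\Big(\int F^4\Big)^{1/4}\ll\Big(\int|T|\Big)^{1/2}\rho^{1/4}(N\log N)^{3/4}.$$
This is the stated lower bound. For $b_n=\Lambda(n)$ we have $\rho\sim1$, and the matching upper bound follows from Cauchy–Schwarz. ∎

## 3. A rigidity lemma

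We begin with two elementary facts. The first goes back to Vinogradov.

**Lemma 6.** *Let $0<\lambda\le1$ and $0<\delta\le\lambda/8$, and let $V\ge2/\lambda$ be an integer. Suppose that $\|n\gamma\|\le\delta$ for at least $\lambda V$ integers $n\in[1,V]$. Then there is an integer $1\le q\le2/\lambda$ with $\|q\gamma\|\le32\delta/(\lambda^2V)$.*

*Proof.* Two of these integers differ by some $q\le2/\lambda$. Then $\sigma=\|q\gamma\|\le2\delta$, and we may suppose that $\sigma>0$.

Along a residue class modulo $q$, the point $n\gamma$ moves in steps of length $\sigma$ through a total distance at most $\sigma V/q$. It passes through the arc $[-\delta,\delta]$ at most $\sigma V/q+2$ times. Each passage contains at most $2\delta/\sigma+1\le4\delta/\sigma$ points. Summing over the classes gives $\lambda V\le4\delta V+8\delta q/\sigma$, and the result follows. ∎

A *parallelogram* with sides $v,w$ is a quadruple of integers $a,\ a+v,\ a+w,\ a+v+w$. For a function $G$ defined on it, write
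$$\square G=G(a+v+w)-G(a+v)-G(a+w)+G(a).$$

**Lemma 7.** *Let $E$ have density $\lambda$ in an interval of $L$ integers, where $\lambda^4L\ge32$. Then at least $\lambda^4L^2/8$ pairs $(v,w)$ with $\lambda^4L/32\le|v|,|w|<L$ occur as the sides of a parallelogram in $E$.*

*Proof.* By Cauchy–Schwarz, $E$ contains at least $|E|^4/(2L)$ parallelograms. So at least $\lambda^4L^2/2$ pairs $(v,w)$ occur. At most $\lambda^4L^2/4+4L$ of them have $\min(|v|,|w|)<\lambda^4L/32$. ∎

**Convention.** From now on $\varepsilon=c_0/10$ is fixed, and $X$ tends to infinity along a sequence. We write $B\lessapprox B'$, or $B'\gtrapprox B$, for $B\le X^{o(1)}B'$. The $o(1)$ is uniform in all auxiliary variables. In particular, logarithms and divisor functions of integers of size $X^{O(1)}$ are $\lessapprox1$. In the next lemma, the rate of the $o(1)$ in the conclusion depends only on the rate in the hypothesis.

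**Lemma 8.** *Let $A,M$ be integers with $X^\varepsilon/2\le A\le M\le X$. Let $\mathcal A\subset[A,2A)$ be a set of $\gtrapprox A$ integers, and let $\chi:\mathcal A\to\mathbb T$ be a Freiman $2$-homomorphism. Suppose that, for some $\theta\in\mathbb T$,*
$$\|a\chi(a)-\theta\|\le1/M\qquad(a\in\mathcal A).\tag{5}$$
*Then there is a positive integer $q\lessapprox1$ such that $\|q\chi(a)\|\lessapprox X^\varepsilon/(AM)$ for $\gtrapprox AX^{-\varepsilon}$ elements $a\in\mathcal A$.*

*Proof.* Put $Z=X^{\varepsilon/8}$.

*(a) A multiple of $\chi$ is nearly linear.* At least half of the gaps between consecutive elements of $\mathcal A$ are at most $2A/(|\mathcal A|-1)\lessapprox1$. So there is $1\le u\lessapprox1$ for which
$$\mathcal A_1=\{a\in\mathcal A:a+u\in\mathcal A\}$$
has size $\gtrapprox A$. The difference $\gamma=\chi(a+u)-\chi(a)$ is the same for all $a\in\mathcal A_1$. Subtracting (5) at $a$ from (5) at $a+u$ gives
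$$u\chi(a)+(a+u)\gamma\equiv s(a)\pmod1\qquad(a\in\mathcal A_1),\tag{6}$$
where $s(a)$ is real and $|s(a)|\le2/M$. On any parallelogram in $\mathcal A_1$, the number $\square s$ is an integer of size at most $8/M$. Hence $\square s=0$.

*(b) The slope $\gamma$ is nearly rational.* Multiply (6) by $a$ and use (5):
$$a(a+u)\gamma\equiv as(a)-u\theta+O(u/M)\pmod1.$$
Apply $\square$ on a parallelogram in $\mathcal A_1$. The left side gives $2vw\gamma$. Because $\square s=0$, the term $as(a)$ gives
$$(v+w)s(a+v+w)-vs(a+v)-ws(a+w).$$
Therefore
$$\|2vw\gamma\|\ll(|v|+|w|+u)/M.$$

Let $L=\lfloor A/Z\rfloor$, and choose an interval of $L$ integers in which $\mathcal A_1$ has density $\gtrapprox1$. By Lemma 7 and the divisor bound, there are $\gtrapprox L^2$ distinct integers $n=2|vw|\in[1,2L^2]$ with $\|n\gamma\|\ll L/M$. Since $L/M\le1/Z$, Lemma 6 applies. It gives $1\le q_1\lessapprox1$ with
$$\|q_1\gamma\|\lessapprox\frac1{LM}\ll\frac Z{AM}.$$

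*(c) Improving the precision.* Put $q=q_1u$. Multiplying (6) by $q_1$ shows that $q\chi(a)\equiv\sigma(a)\pmod1$ on $\mathcal A_1$, where $\sigma(a)$ is real and $|\sigma(a)|\lessapprox Z/M$. As in (a), $\square\sigma=0$ on parallelograms in $\mathcal A_1$.

By (5), $a\sigma(a)$ lies within $q/M$ of the set $q\theta+\mathbb Z$. Also $|a\sigma(a)|\lessapprox Z$. By the pigeonhole principle, there are a real number $\tau$ and a set $\mathcal A_2\subset\mathcal A_1$ of size $\gtrapprox A/Z$ such that
$$\sigma(a)=\frac\tau a+O\Big(\frac q{AM}\Big)\qquad(a\in\mathcal A_2).\tag{7}$$
By Lemma 7, $\mathcal A_2$ contains a parallelogram with $|v|,|w|\gtrapprox A/Z^4$. On it,
$$|\square(1/a)|=\Big|\int_0^v\!\!\int_0^w\frac{2\,dt\,dt'}{(a+t+t')^3}\Big|\gg\frac{|vw|}{A^3}\gtrapprox\frac1{AZ^8}.$$
Applying $\square$ to (7) therefore gives $|\tau|\lessapprox Z^8/M$. Substituting this into (7), we obtain $|\sigma(a)|\lessapprox Z^8/(AM)=X^\varepsilon/(AM)$ on $\mathcal A_2$. ∎

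## 4. Proof of Theorem 2

Suppose that the theorem is false. Then $\mathcal U(X)\gtrapprox1$ along some sequence $X\to\infty$. We shall contradict (1).

Let $f=\mu_X$, and apply Input B with a prime $R\in(10X,20X]$. Each resulting shift $h$ has a representative in $(-X,X)$, since its correlation is nonzero. We obtain a set of integers $H\subset(-X,X)$ with $|H|\gtrapprox X$, a Freiman $8$-homomorphism $\varphi:H\to\mathbb T$, and a number $\lambda\gtrapprox1$, such that
$$\Big|\sum_nf(n)f(n+h)e(\varphi(h)n)\Big|\ge\lambda X\qquad(h\in H).\tag{8}$$
The formula
$$\psi(h-h')=\varphi(h)-\varphi(h')$$
gives a well-defined Freiman $2$-homomorphism $\psi:H-H\to\mathbb T$.

### Step 1. Bilinear decomposition

For suitable $z_h$ of modulus $1$, the function
$$\Phi(n)=\sum_{h\in H}z_hf(n+h)e(\varphi(h)n)$$
satisfies $|\Phi|\le2X$ and $\sum_{n\le X}\mu(n)\Phi(n)\gtrapprox X^2$.

Write $\mu=\mu'+\mu''$, where $\mu'$ is the restriction of $\mu$ to $n\le X^\varepsilon$. Vaughan's identity reads
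$$\mu=2\mu'-(\mu'*\mu')*1+\mu''*(\mu''*1).$$
The first term contributes $O(X^{1+\varepsilon})$. Split each of the other two convolutions into dyadic ranges $a\in[A,2A)$ and $m\in[M,2M)$, where $AM\le X$. Their coefficients are $\lessapprox1$ in absolute value. Since $am<4X<R$, we may remove the condition $am\le X$ by Fourier expansion modulo $R$, at the cost of a factor $O(\log X)$.

We find $A$, $M$, a frequency $\xi\in\mathbb T$, and a function $\beta:\mathbb Z\to[-1,1]$ supported in $[M,2M)$, such that
$$\sum_{A\le a<2A}\Big|\sum_m\beta(m)e(\xi am)\Phi(am)\Big|\gtrapprox X^2.\tag{9}$$
Moreover, one of the following holds:

* **Type I:** $A\le X^{2\varepsilon}$ and $\beta=1_{[M,2M)}$.
* **Type II:** $X^\varepsilon/2\le A\le M$.

In the second case we have named the shorter variable $a$.

The inner sum in (9) is at most $2MX$. Hence $AM\gtrapprox X$, and the inner sum is $\gtrapprox MX$ for $\gtrapprox A$ values of $a$. Call these values *good*.

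### Step 2. Transferring the frequencies to β

Put
$$C_k(\theta)=\sum_m\beta(m)\beta(m+k)e(\theta m).$$
We claim that for each good $a$ there are $\gtrapprox M$ integers $k$ with
$$0<|k|<M,\qquad ak\in H-H,\qquad|C_k(a\psi(ak))|\gtrapprox M.\tag{10}$$

Split $H$ into residue classes modulo $a$. For a class $t$, let $\mathcal J=\{j:t+aj\in H\}$, and write $\varphi_j=\varphi(t+aj)$. For some $t$,
$$\Big|\sum_{j\in\mathcal J}z_{t+aj}\sum_m\beta(m)f(t+a(m+j))\,e((\xi+\varphi_j)am)\Big|\gtrapprox\frac{MX}A\ge M^2.$$
Put $\ell=m+j$. The factor $f(t+a\ell)$ is nonzero for only $O(X/A)\lessapprox M$ values of $\ell$. Cauchy–Schwarz in $\ell$ gives
$$\sum_\ell\Big|\sum_{j\in\mathcal J}z_{t+aj}\,\beta(\ell-j)\,e((\xi+\varphi_j)a(\ell-j))\Big|^2\gtrapprox M^3.$$
Expand the square and use $\varphi_j-\varphi_{j'}=\psi(a(j-j'))$. This yields
$$\sum_{j,j'\in\mathcal J}\big|C_{j-j'}\big(a\psi(a(j-j'))\big)\big|\gtrapprox M^3.$$
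Each difference $k=j-j'$ occurs at most $|\mathcal J|\lessapprox M$ times. Also $|C_k|\le M$, and $C_k=0$ for $|k|\ge M$. The term $k=0$ is negligible because $M\gtrapprox X^{1/2}$. The claim follows.

### Step 3. Many values of ψ are nearly rational

We claim that there is a set $Y\subset H-H$ with $|Y|\gtrapprox X^{1-2\varepsilon}$ such that, for each $y\in Y$,
$$\|q\psi(y)\|\lessapprox X^{2\varepsilon-1}\quad\text{for some integer }1\le q\lessapprox X^{2\varepsilon}.\tag{11}$$

*Type I.* Here $C_k$ is a geometric sum, so $|C_k(\theta)|\le1/(2\|\theta\|)$. Fix one good $a$. By (10), $\|a\psi(ak)\|\lessapprox1/M$ for $\gtrapprox M$ values of $k$. Since $M\gtrapprox X^{1-2\varepsilon}$, the claim holds with $y=ak$ and $q=a$.

*Type II.* By the large sieve, a $1/M$-separated set of points at which $|C_k|\ge\delta M$ has at most $2\delta^{-2}$ elements. Thus, for each $k$, the frequencies $a\psi(ak)$ occurring in (10) lie in $\lessapprox1$ arcs of radius $1/M$.

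There are $\gtrapprox AM$ pairs $(a,k)$ satisfying (10). So for $\gtrapprox M$ nonzero values of $k$, there are $\theta_k\in\mathbb T$ and a set $\mathcal A_k\subset[A,2A)$ of size $\gtrapprox A$ such that
$$ak\in H-H,\qquad\|a\psi(ak)-\theta_k\|\le1/M\qquad(a\in\mathcal A_k).$$
The map $a\mapsto\psi(ak)$ is a Freiman $2$-homomorphism on $\mathcal A_k$. Apply Lemma 8 for each such $k$, and recall that $AM\gtrapprox X$. We obtain $\gtrapprox X^{1-\varepsilon}$ pairs $(a,k)$ for which $y=ak$ satisfies (11). By the divisor bound, these give $\gtrapprox X^{1-\varepsilon}$ distinct values of $y$. This proves the claim.

### Step 4. The contradiction

The points of $\mathbb T$ permitted by (11) can be covered by $\lessapprox X^{4\varepsilon}$ arcs of length $1/X$. So $\psi$ maps some set $Y_1\subset Y$ of size $\gtrapprox X^{1-6\varepsilon}$ into a single such arc.

Since $H+Y_1\subset(-3X,3X)$, Cauchy–Schwarz gives at least
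$$\frac{|H|^2|Y_1|^2}{6X}\gtrapprox X^{3-12\varepsilon}$$
solutions of $h+y=h'+y'$ with $h,h'\in H$ and $y,y'\in Y_1$. As $\varphi$ is a Freiman $3$-homomorphism, each solution satisfies
$$\|\varphi(h)-\varphi(h')\|=\|\psi(y')-\psi(y)\|\le1/X.$$
Each pair $(h,h')$ occurs in $O(X)$ solutions. Fixing a suitable $h'$, we find $\gtrapprox X^{1-12\varepsilon}$ elements $h\in H$ for which $\varphi(h)$ lies in one arc of length $2/X$.

Divide this arc into $\lessapprox1$ pieces of length at most $\lambda/(20X)$. Take $\theta$ in a piece that contains $\varphi(h)$ for the largest number of these $h$. The derivative of the sum in (8) with respect to its frequency is at most $2\pi X^2$ in absolute value. Hence
$$\Big|\sum_nf(n)f(n+h)e(\theta n)\Big|\ge\lambda X/2$$
for $\gtrapprox X^{1-12\varepsilon}$ values of $h$.

Write $\widehat f(\alpha)=\sum_nf(n)e(n\alpha)$. Parseval's identity and (1) now give
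$$X^{3-12\varepsilon}\lessapprox\sum_h\Big|\sum_nf(n)f(n+h)e(\theta n)\Big|^2=\int_0^1|\widehat f(\alpha+\theta)|^2|\widehat f(\alpha)|^2\,d\alpha\ll X^{3-2c_0}.$$
This is impossible, because $12\varepsilon<2c_0$. Theorem 2 is proved, and with it Theorem 1. ∎

## References

[BH] R. C. Baker and G. Harman, *Exponential sums formed with the Möbius function*, J. London Math. Soc. (2) 43 (1991), 193–198.

[CHHL] L. Chou, S. Haag, J. Huryn and A. Ledoan, *The error term in counting prime pairs*, arXiv:2308.14888.

[EJLT] E. Eckels, S. Jin, A. Ledoan and B. Tobin, *Linnik's large sieve and the $L^1$ norm of exponential sums*, Bull. London Math. Soc. 55 (2023), 843–853.

[Gol] D. A. Goldston, *The major arcs approximation for an exponential sum over primes*, Acta Arith. 92 (2000), 169–179.

[Gow] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001), 465–588.

[GT] B. Green and T. Tao, *Quadratic uniformity of the Möbius function*, Ann. Inst. Fourier 58 (2008), 1863–1935.

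[HS] A. J. Harper and K. Soundararajan, *Lower bounds for the variance of sequences in arithmetic progressions: primes and divisor functions*, arXiv:1602.01984.

[L] J. Leng, *Improved quadratic Gowers uniformity for the Möbius function*, arXiv:2212.09635.

[M] D. Mastrostefano, *A lower bound for the variance of generalized divisor functions in arithmetic progressions*, arXiv preprint, April 2020.

[O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, 30 September 2026, github.com/openai/math.

[P] S. Peluse, *On the polynomial Szemerédi theorem in finite fields*, Duke Math. J. 168 (2019), 749–774.

[TT] T. Tao and J. Teräväinen, *Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions*, arXiv:2107.02158.

[V] R. C. Vaughan, *The $L^1$ mean of exponential sums over primes*, Bull. London Math. Soc. 20 (1988), 121–123.
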